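\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\SF}{\mathcal F}
\newcommand{\Ct}{\mathcal C_{tem}^+}
\newcommand{\Cc}{\mathcal C_c^+}
\newcommand{\1}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Uniqueness, speed and fluctuations of the front\\ of the KPP equation with branching noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
For every parameter above the critical value, the one-dimensional KPP equation with branching noise has exactly one travelling wave. We prove this, and show that the wave attracts every surviving solution whose support is bounded to the right. The convergence holds in total variation, at an exponential rate that does not depend on the initial condition. The right markers of all these solutions have the same deterministic speed almost surely, and they satisfy an invariance principle with positive variance. We also prove complete convergence, extinction at the critical value, and exponential decay below it.
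\end{abstract}

\noindent{\bf MSC subject classification.} Primary 60H15; Secondary 35R60, 60K35.

\section{Introduction}

We study non-negative solutions of the KPP equation with branching noise,
\begin{equation}\label{spde}
\partial_t u=\partial_{xx}u+\theta u-u^2+\sqrt u\,\dot W,\qquad t>0,\ x\in\RR,
\end{equation}
where $\dot W$ is space-time white noise and $\theta>0$. A solution models the density of a population whose members diffuse, branch and compete locally. It is a scaling limit of long-range contact processes \cite{MT95}.

The state space $\Ct$ consists of the continuous $f\ge0$ for which the norms $\sup_x f(x)e^{-\lambda|x|}$, $\lambda>0$, are finite. Its compactly supported members form $\Cc$. By Tribe \cite[Theorem 2.2]{T96}, a solution started from $f\in\Ct$ exists and has a unique law $\PP_f$. These laws depend continuously on $f$ and are strong Markov. Put
\[
\tau=\inf\{t:u_t\equiv0\},\qquad q(f)=\PP_f(\tau<\infty).
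\]
Mueller and Tribe \cite{MT94} found a critical value $\theta_c\in(0,\infty)$: for $f\in\Cc\setminus\{0\}$, one has $q(f)=1$ if $\theta<\theta_c$ and $q(f)<1$ if $\theta>\theta_c$.

The equation is self-dual \cite{HT04}, \cite[Section 2]{K17}. Write $\ip fg=\int fg$. If $u,\tilde u$ are independent solutions started from $f,g\in\Ct$, then
\begin{equation}\label{dual}
\EE\, e^{-2\ip{u_s}{\tilde u_{t-s}}}\quad\text{does not depend on }s\in[0,t].
\end{equation}
For $\theta>\theta_c$, Horridge and Tribe \cite{HT04} used this to show that initial conditions spread uniformly over $\RR$ are attracted to the stationary law $\mu$ characterized by
\begin{equation}\label{mu}
\int e^{-2\ip hg}\mu(dh)=q(g),\qquad g\in\Cc.
\end{equation}

Our main interest is the \emph{right marker} $R(f)=\sup\{x:f(x)>0\}$, where $R(0)=-\infty$. We write $R_t=R(u_t)$ and $\hat u_t=u_t(R_t+\cdot)$. A \emph{travelling wave} is a law $\nu$ on $\{f:R(f)=0\}$ such that, under $\PP_\nu$, the solution survives almost surely and every $\hat u_t$ has law $\nu$. Travelling waves exist for $\theta>\theta_c$; see \cite[Theorem 3.8]{T96} and \cite[Theorem 1.6, Proposition 1.7]{K17}.

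The closest earlier result is due to Kliem \cite{K19}. For $\theta>\theta_c$ she found a constant $B>0$ such that $R_t/t\to B$ almost surely for the maximal solution $u^{*,l}$ issued from the negative half-line, and for certain travelling waves. She obtained convergence in probability and in $L^1$ when $R(f)<\infty$ and $f$ is bounded away from zero on a left half-line. Her results do not cover compactly supported initial conditions. Uniqueness of the wave and the subcritical behaviour of the marker are left open in \cite{K19}, and complete convergence is posed as a problem in \cite{K17}.

The contact process suggests the answers. In the nearest-neighbor case, the process seen from its right edge has a unique invariant law and the edge has Gaussian fluctuations \cite{GP87,Ku89}. Mountford and Sweet \cite{MS00} extended the central limit theorem to finite range. Bezuidenhout and Grimmett \cite{BG90} proved complete convergence and extinction at criticality. These results come with no uniformity in the range, so they do not pass to the limit \eqref{spde}.

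To state our main result, consider Borel sets $A$ of paths $(u_s)_{s\ge0}$ along which $R_s$ is always finite. We call $A$ a \emph{front event of depth $\ell$} if membership in $A$ depends only on $(R_s-R_0,\ \hat u_s|_{[-\ell,0]})_{s\ge0}$.

\begin{theorem}\label{T1}
Let $\theta>\theta_c$. There is exactly one travelling wave $\nu$. There are constants $B,\sigma,c,C\in(0,\infty)$, depending only on $\theta$, such that the following holds for every $f\in\Ct\setminus\{0\}$ with $R(f)<\infty$.
\begin{enumerate}
\item[(a)] For all $t\ge0$ and all front events $A$ of depth $ct$,
\[
\big|\PP_f(u_{t+\cdot}\in A)-(1-q(f))\,\PP_\nu(A)\big|\le Ce^{-ct}.
\]
\item[(b)] $R_t/t\to B$ almost surely on $\{\tau=\infty\}$. Moreover $\EE_\nu R_t=Bt$, and $\EE_fR_t\le R(f)+Bt+C$ if $q(f)=0$.
\item[(c)] Under $\PP_f(\,\cdot\mid\tau=\infty)$, the variable $(R_t-Bt)/(\sigma\sqrt t)$ converges in law to a standard normal, and the process $s\mapsto(R_{\lfloor ns\rfloor}-Bns)/(\sigma\sqrt n)$ converges in law to Brownian motion.
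\end{enumerate}
\end{theorem}

By (b), $B$ is the constant of \cite{K19}. Our proof of its positivity does not rely on that paper. The second result describes the solution behind the front.

\begin{theorem}\label{T2}
Let $\theta>\theta_c$, $f\in\Ct$ and $|\gamma|<B$. Under $\PP_f$, the law of $u_t(\gamma t+\cdot)$ converges weakly to $q(f)\delta_0+(1-q(f))\mu$. In particular, every stationary law is a mixture of $\delta_0$ and $\mu$.
\end{theorem}

The third result shows that the range $\theta>\theta_c$ is the whole survival phase, and that the motion of the marker characterizes $\theta_c$.

\begin{theorem}\label{T3}
(a) If $\theta=\theta_c$, then $q(f)=1$ for all $f\in\Cc$.

(b) If $\theta<\theta_c$, there are $c,C>0$ such that $\PP_f(\tau>t)\le Ce^{-ct}\ip f1$ for $f\in\Cc$ and $t\ge1$. For every $f\in\Ct$ with $R(f)<\infty$, almost surely $R_t\le-e^{ct}$ for all large $t$.
\end{theorem}

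We do not determine the speed at $\theta=\theta_c$ for initial conditions of infinite mass, nor whether $B\to0$ as $\theta\downarrow\theta_c$.

Several ideas come from particle systems. The block construction follows \cite{BG90}, and the contour and restart arguments follow Durrett \cite{D84}. The use of a coupled region to shield the front is due to \cite{MS00}. The proof of Theorem \ref{T3}(b) adapts an idea of Swart \cite{S18}, who turned a harmonic function for one parameter into a subharmonic one for a larger parameter. In place of a graphical representation we use local estimates that hold uniformly over all densities, however large or small.

Constants $c,C\in(0,\infty)$ may change at each occurrence. They never depend on time or on the initial condition unless this is stated.

\medskip
\emph{Outline.} Section \ref{S2} contains the local estimates. Section \ref{S3} compares \eqref{spde} with oriented percolation whenever survival is possible. In Section \ref{S4} we couple two arbitrary fronts and prove Theorems \ref{T1} and \ref{T2}. Theorem \ref{T3} is proved in Section \ref{S5}. The appendix states the superprocess facts and couplings used throughout.

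\section{Preliminary results}\label{S2}

In this section $\theta>0$ is arbitrary.

\subsection{Size, seeds and pruning}

A \emph{lattice interval} is a closed interval of positive length with endpoints in $\ZZ\cup\{\pm\infty\}$. The \emph{size} of $f$ in a lattice interval $J$ is
\[
N_J(f)=\sum_{j\in\ZZ:\,[j,j+1]\subset J}\Big(1\wedge\int_j^{j+1}f\Big),\qquad N=N_\RR.
\]
Given an even function $\phi\in\Cc\setminus\{0\}$, put $\phi_x=\phi(\cdot-x)$. We say that $f$ has a \emph{seed} at $x\in\ZZ$ if $f\ge\phi_x$.

For a closed interval $J$ let $\chi_J(x)=(1-\mathrm{dist}(x,J))_+$. The \emph{pruned process} $u^J$ is multiplied by $\chi_J$ at times $0,1,2,\dots$ and solves \eqref{spde} in between. At an integer time, $u^J_n$ denotes the value before multiplication. By monotonicity (Section \ref{A2}), $u^J$ is stochastically increasing in $J$ and in its initial condition.

\subsection{Estimates on right markers}

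The first estimate combines a singular test function, in the manner of Iscoe \cite{I88}, with the competition term.

\begin{lemma}\label{speed}
For every $\lambda>0$ there is $C_\lambda$ such that, if $R(f)\le0$ and $t,x\ge0$,
\[
\PP_f\Big(\sup_{s\le t}R_s>x\Big)\le C_\lambda e^{(\theta+\lambda^2)t-\lambda x}.
\]
\end{lemma}

\begin{proof}
We may assume $x\ge2$. Let $K=\theta+\lambda^2$. For $\epsilon>0$ set
\[
z(y)=\sinh^2\big(\lambda(x-y)_+/2\big),\qquad h=\frac{3\lambda^2}{\epsilon+z}.
\]
For $y<x$ we have $(z')^2=\lambda^2z(1+z)$ and $z''=\lambda^2(z+\frac12)$. Hence $h$ is $C^1$ and satisfies $h''\le\lambda^2h+h^2/2$ away from $x$. On $[0,1]$ we have $h\le Ce^{-\lambda x}$ and $|h'|+|h''|\le Ch$, with $C$ depending only on $\lambda$.

Choose a smooth $\eta:\RR\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $V_s=e^{K(t-s)}\eta^4h$. This is an admissible test function, since $\EE_fu_s$ is integrable on $[0,\infty)$ by \eqref{mom}. By It\^o's formula, the drift of $1-e^{-\ip{u_s}{V_s}}$ is
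\[
e^{-\ip{u_s}{V_s}}\int\Big[u_s\big(\partial_sV_s+V_s''+\theta V_s-\tfrac12V_s^2\big)-u_s^2V_s\Big]dy.
\]
The integrand is non-positive outside $[0,1]$. On $[0,1]$ it is at most
\[
e^{K(t-s)}h\,(C\eta^2u_s-\eta^4u_s^2)\le C'e^{K(t-s)-\lambda x}.
\]
Thus $Z_s=1-e^{-\ip{u_s}{V_s}}+C'K^{-1}e^{K(t-s)-\lambda x}$ is a non-negative supermartingale, and
\[
\PP_f\Big(\sup_{s\le t}Z_s\ge\tfrac12\Big)\le2C'K^{-1}e^{Kt-\lambda x}.
\]
If $R_s>x$ for some $s\le t$, the event on the left occurs for all small $\epsilon$. Fatou's lemma completes the proof.
\end{proof}

We also use the mirror image of this lemma. Unless a value is specified, we take $\lambda=1$.

\begin{lemma}\label{local}
(a) $\EE_f\ip{u_t}g\le\theta(1-e^{-\theta t})^{-1}\ip g1$ for $f\in\Ct$, $g\in\Cc$ and $t>0$.

(b) For every $D>0$, $\ \inf\{\PP_f(R_1\le-D):R(f)\le0\}>0$.

(c) There is $C_0\ge1$ such that $\PP_f(\tau\le1)\ge e^{-C_0N(f)}$ for $f\in\Cc$.
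\end{lemma}

\begin{proof}
(a) By duality, $\EE_f[1-e^{-2\epsilon\ip{u_t}g}]\le\PP_{\epsilon g}(\tau>t)$. Apply \eqref{feller}, divide by $2\epsilon$ and let $\epsilon\downarrow0$.

(b) Choose $y$ so that the bound of Lemma \ref{speed} is at most $1/4$ for $t=1$, $x=y$. By (a) there is $K$ such that, with probability at least $1/2$, we can write $u_{1/2}=g_1+g_2$ with $R(g_1)\le-D-y$ and $\ip{g_2}1\le K$. After a further time $1/2$, the solution from $g_1$ lies to the left of $-D$ with probability at least $3/4$. The solution from $g_2$ is extinct with probability at least $e^{-CK}$. Now use subadditivity.

(c) For $f$ supported in $[-1,1]$, Lemma \ref{speed} and (a) show that $\ip{u_{1/2}}1$ is tight, uniformly in $f$. So \eqref{feller} gives
\[
\PP_f(\tau\le1)\ge c\vee e^{-C\ip f1}\ge e^{-C'(1\wedge\ip f1)}.
\]
Decompose a general $f$ by the partition of unity $(1-|\cdot-j|)_+$, $j\in\ZZ$, and use subadditivity.
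\end{proof}

\subsection{Creation of seeds}

Here the constants may depend on $\phi$. It is essential that the next bound is linear in the mass.

\begin{lemma}\label{seed}
There are $a,c>0$ with the following property. If $f\in\Cc$ is supported in a lattice interval $J$ and $m=\ip f1\le1$, then
\[
\PP_f\big(u_1\text{ has a seed at some }x\in J\text{ with }R_1\le x+a\big)\ge cm.
\]
\end{lemma}

\begin{proof}
Let $g(y)=\sin^2(\pi y)\1_J(y)$. Duality and Jensen's inequality give
\[
2\,\EE_f\ip{u_{1/2}}{\1_J}\ge\EE_g\big[1-e^{-2\ip f{u_{1/2}}}\big]\ge\int f(y)\,\EE_g\big[1-e^{-2u_{1/2}(y)}\big]dy\ge cm.
\]
To bound the last expectation below, reduce to $J=[0,1]$ by monotonicity and translation. It is then continuous in $y$, and positive by Lemma \ref{pos}. Since $\EE_f\ip{u_{1/2}}1^2\le Cm$, we obtain for large $K$
\begin{equation}\label{one}
\EE_f\Big[\ip{u_{1/2}}{\1_J}\,e^{-4\ip{u_{1/2}}1}\Big]\ge e^{-4K}(cm-Cm/K)\ge c'm.
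\end{equation}

Let $Q$ be the law of the process that follows \eqref{spde} on $[0,\frac12]$ and super-Brownian motion on $[\frac12,1]$. By Lemma \ref{pos} we can choose $a$ such that, with probability $p>0$, a cluster in \eqref{cluster} exceeds $\sup_{|z|\le1}\phi_z$ and has right marker at most $a-1$. The event $G$ in the statement occurs if $u_1$ consists of a single such cluster, rooted in $J$. Hence $Q(G)$ is at least $4p$ times the left side of \eqref{one}, so $Q(G)\ge cm$.

By \eqref{gir}, $d\PP_f/dQ=e^{M-A/2}$, where $A=\int_{1/2}^1\ip{(\theta-u_s)^2}{u_s}\,ds$ and $M$ has second moment $E^QA$ under $Q$. Since $P_sf\le1$ for $s\ge\frac12$, the bound \eqref{mom} gives $E^QA\le Cm$. Therefore
\[
\PP_f(G)\ge e^{-K}Q\big(G,\ |M|\le K/2,\ A\le K\big)\ge e^{-K}\big(cm-4Cm/K^2-Cm/K\big).
\]
Take $K$ large.
\end{proof}

With this $a$, a seed of $f$ at $x$ is called \emph{leading} if $R(f)\le x+a$.

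\begin{corollary}\label{seeds}
(a) There is $c_0>0$ such that $\PP_f(u_1\text{ has no seed in }J)\le e^{-c_0N_J(f)}$ for all $f\in\Ct$ and all lattice intervals $J$.

(b) If $R(f)<\infty$, then $\PP_f(u_1\equiv0\text{ or }u_1\text{ has a leading seed})\ge c$.
\end{corollary}

\begin{proof}
(a) We may assume that $J$ is bounded. Lemma \ref{seed} and monotonicity give a seed with probability at least $c(1\wedge N_J(f))/2$. This settles the case of bounded $N_J(f)$.

Given an integer $D$, go through $J$ from left to right and select $k=\lfloor N_J(f)/(2D+3)\rfloor$ lattice intervals $J_i$, each of size at least $1$, separated by gaps of length $2D+1$. Choose $f_i\le f$ of mass $1/2$, supported in $J_i$. For $D$ large, Lemmas \ref{speed} and \ref{seed} show that, with probability at least $c/4$, the solution from $f_i$ stays within distance $D$ of $J_i$ up to time $1$ and then has a seed in $J_i$. By Lemma \ref{disjoint}, the probability of no seed is at most $(1-c/4)^k$.

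(b) If $\ip f1\le1$, use \eqref{feller}. Otherwise choose $y\in\RR$ such that $v_0=f\chi_{[y+1,\infty)}$ has mass $1$. Then $w_0=f-v_0$ has $R(w_0)\le y+1$. Run the two-class coupling of Section \ref{A2}. By Lemma \ref{seed}, $v_1$ has a leading seed at some $x\ge y-1$ with probability at least $c$. Given $v$, Lemma \ref{local}(b) shows that $R(w_1)\le y-1$ with probability at least $c$.
\end{proof}

\subsection{Restarting}

We use the following standard observation twice.

\begin{lemma}\label{restart}
Consider a procedure consisting of successive rounds. Suppose that, given the earlier rounds, each round is the last with probability at least $p>0$, and its duration $d$ satisfies $\PP(d>t,\text{ not last})\le Ce^{-ct}$. Then the starting time of the last round has an exponential tail, with constants depending only on $p,c,C$.
\end{lemma}

\begin{proof}
For small $\delta>0$, the conditional expectation of $e^{\delta d}\1_{\{\text{not last}\}}$ is at most $1-p/2$. Summing over the number of rounds bounds the exponential moment of order $\delta$ by $2/p$.
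\end{proof}

\section{Comparison with oriented percolation}\label{S3}

In this section we assume only that $q(f)<1$ for some $f\in\Cc$. On survival, $q(u_n)=\PP_f(\tau<\infty\mid\SF_n)\to0$. Since $u_n\in\Cc$ and $q$ is decreasing,
\begin{equation}\label{small}
\inf\{q(\phi):\phi\in\Cc\text{ even}\}=0.
\end{equation}

\subsection{A finite-size criterion}

Given $\phi$ and an integer $L$, put $M=11L$ and $I_j=Mj+[-2L,2L]$. We say that $f$ \emph{occupies site} $j\in\ZZ$ if it has a seed in $I_j$. Fix $\epsilon_0=72^{-38}$.

\begin{proposition}\label{brick}
There are $\phi$ with $q(\phi)<1$ and integers $L,S\ge2$ with the following property. Let $J=[-4L,15L]$, and start $u^J$ from $\phi_x$, where $x\in(I_0\cup I_1)\cap\ZZ$. With probability greater than $1-\epsilon_0$, the support of $u^J$ stays in $[-5L,16L]$ up to time $S$, and $u_S^J$ occupies both $0$ and $1$.
\end{proposition}

\begin{proof}
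Let $\epsilon=\epsilon_0/140$. Choose $\phi$ with $q(\phi)<\epsilon^4$, and then $K$ with $e^{-c_0K}\le\epsilon$.

\emph{Step 1. The top or the sides of a box carry much mass.} Let $\xi_k=u_k^{[-L,L]}$, started from $\phi$, and write $\chi=\chi_{[-L,L]}$. Define
\[
F_n^\pm=\sum_{0\le k<n}N_{\pm[L,\infty)}(\xi_k),\qquad U_n^\pm=N_{\pm[0,\infty)}(\xi_n),\qquad Z=F_n^++F_n^-+U_n^++U_n^-.
\]
By subadditivity and Lemma \ref{local}(c),
\[
q(\xi_k)\ge q(\chi\xi_k)\,q((1-\chi)\xi_k)\ge\EE[q(\xi_{k+1})\mid\SF_k]\,e^{-C_0N((1-\chi)\xi_k)}.
\]
Thus $q(\xi_n)e^{-C_0(F_n^++F_n^-)}$ is a supermartingale. Applying Lemma \ref{local}(c) once more gives $\EE e^{-C_0Z}\le q(\phi)$, and so
\[
\PP(Z\le4K)\le\PP(Z=0)+e^{4C_0K}\big(q(\phi)-\PP(Z=0)\big).
\]
Here $\PP(Z=0)$ is the probability that the unpruned solution is supported in $[-L,L]$ at integer times and dies by time $n$. It tends to $q(\phi)$ as $L\wedge n\to\infty$. Hence there is $n_0$ such that $\PP(Z\le4K)\le\epsilon^4$ for $L,n\ge n_0$. Lemma \ref{fkg} and symmetry now yield
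\begin{equation}\label{either}
\PP(F_n^+\le K)\ \PP(U_n^+\le K)\le\epsilon^2\qquad(L,n\ge n_0).
\end{equation}

\emph{Step 2. The height of the box.} Let $T=\min\{n:\PP(F_n^+\le K)\le\epsilon\}$. Lemma \ref{speed} shows that $T\to\infty$ as $L\to\infty$. By \eqref{either},
\begin{equation}\label{top}
\PP(U_n^+\le K)\le\epsilon\qquad(n_0\le n<T).
\end{equation}
Since $N(\chi\xi_k)\le2L+2$, the chain dies in each step with probability at least $e^{-C_0(2L+2)}$. For $n=\lceil e^{C_0(2L+2)}\rceil$ it follows that $\PP(U_n^+=0)\ge1-e^{-1}$, so $T\le n$.

Now apply Lemma \ref{speed} with $\lambda=3C_0$ after each pruning. For $L$ large, any interval $J'$ and any initial condition,
\begin{equation}\label{conf}
\PP\big(u^{J'}\text{ leaves the $L$-neighborhood of $J'$ during }(0,12T]\big)\le CTe^{-3C_0L}\le\epsilon.
\end{equation}
Fix such an $L$, also large enough that $\phi$ is supported in $[-L,L]$ and $\lfloor T/12\rfloor>n_0$.

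\emph{Step 3. Two kinds of moves.} Suppose that $u^J$ has a seed at $x\in[-2L,13L]$ at an integer stopping time. We claim that each of the following events, and each of their mirror images, has conditional probability at least $1-3\epsilon$.
\begin{itemize}
\item \emph{Side move:} a seed appears in $x+[L,2L]$ within $T$ steps.
\item \emph{Top move of a prescribed duration $d\in\{n_0+1,\dots,T\}$:} there is a seed in $x+[0,2L]$ after exactly $d$ steps.
\end{itemize}
Shift so that the seed is at $0$ at time $0$. Then $J\supset[-2L,2L]$ and $u^J$ dominates $\xi$. Put $H_n=\sum_{k<n}N_{[L,2L]}(u_k^J)$. The definition of $T$, together with \eqref{conf} for $\xi$, gives $\PP(H_T\le K)\le2\epsilon$. By Corollary \ref{seeds}(a),
\[
e^{c_0H_n}\,\1\{\text{no seed in $[L,2L]$ at times }1,\dots,n\}
\]
is a supermartingale. So the side move fails with probability at most $2\epsilon+e^{-c_0K}\le3\epsilon$. Similarly, \eqref{top} and \eqref{conf} give $\PP(N_{[0,2L]}(u^J_{d-1})\le K)\le2\epsilon$, and Corollary \ref{seeds}(a) yields the top move.

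\emph{Step 4. Steering.} Let $S=12T$ and fix a target $y\in\{0,M\}$. Make side moves towards $y$ until the seed is within $2L$ of $y$. This takes at most $11$ moves, so the time remaining until $S$ lies in $[T,12T]$. Divide it into $12$ integer durations between $\lfloor T/12\rfloor$ and $T$. Make top moves of these durations, each directed towards $y$. They keep the seed within $2L$ of $y$.

All seeds used lie in $[-2L,13L]$. Taking a union bound over the two targets and adding \eqref{conf}, the probability of failure is at most $2\cdot23\cdot3\epsilon+\epsilon<\epsilon_0$.
\end{proof}

From now on $\phi,L,S$ are fixed. The next lemma uses only the property stated in Proposition \ref{brick}.

\begin{lemma}\label{perc}
Suppose that $f$ occupies $0$. One can construct a solution from $f$ and a stopping time $\zeta S$ with $\zeta\in\{1,2,\dots,\infty\}$ and $\PP(\zeta=n)\le4^{-n}$ for finite $n$, such that $u_{nS}$ occupies more than $1.8n$ of the sites $-n+1,\dots,n$ whenever $1\le n<\zeta$.
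\end{lemma}

\begin{proof}
For $n\ge1$ and $j\in\{-n+1,-n+3,\dots,n-1\}$, the \emph{brick} $(j,n)$ consists of the sites $j,j+1$ during $[(n-1)S,nS]$. We try the brick $(0,1)$. We try $(j,n+1)$ if one of $(j\pm1,n)$ was tried and succeeded.

To try a brick, select a seed in one of its sites and run from it an independent translate of the process in Proposition \ref{brick}. The brick succeeds if the event described there occurs. The intervals $Mj+[-5L,16L]$ belonging to one level are disjoint. By Lemma \ref{disjoint}, we can therefore construct $u$ level by level so that it occupies both sites of each successful brick at the end of that brick. In particular the required seeds exist. Any $k$ given bricks are all tried and fail with probability at most $\epsilon_0^k$.

Let $k_n$ be the number of successful bricks at level $n$, and let $\zeta=\min\{n:k_n\le0.9n\}$. Clearly $\PP(\zeta=1)\le\epsilon_0$. Identify $(j,n)$ with the unit square whose lower left corner is $\frac12(n-1+j,\,n-1-j)$. On $\{\zeta=n\}$, $n\ge2$, the successful squares of levels at most $n$ form an edge-connected set that reaches level $n-1$. Its outer boundary is a circuit through the origin, of length $2\ell$ say.

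The width and height of the set add up to at least $n+k_n$. Hence $\ell\ge n+k_n\ge\frac{19}9k_n$. Exactly $\ell$ edges of the circuit are top or right sides of successful squares, and at most $2k_n$ of these belong to level $n$. Each of the others borders a brick that was tried and failed, and such a brick accounts for at most two of them. The circuit and $n$ thus determine at least $(\ell-2k_n)/2\ge\ell/38$ failed bricks. There are at most $9^\ell$ possible circuits, so
\[
\PP(\zeta=n)\le\sum_{\ell\ge n}\big(9\epsilon_0^{1/38}\big)^\ell=\sum_{\ell\ge n}8^{-\ell}\le4^{-n}.\qedhere
\]
\end{proof}

\subsection{Exponential estimates}

\begin{proposition}\label{exp}
For all $f\in\Ct$,
\begin{equation}\label{e1}
\PP_f(t<\tau<\infty)\le Ce^{-ct}.
\end{equation}
There is $b>0$ such that, for all $f,g\in\Cc$ supported in $[-bt,bt]$,
\begin{align}
\PP_f\Big(\tau>t,\ \inf_{s\ge t}R_s\le0\Big)&\le Ce^{-ct},\label{e2}\\
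\EE_fe^{-2\ip{u_t}g}&\le q(f)+(1-q(f))q(g)+Ce^{-ct}.\label{e3}
\end{align}
\end{proposition}

\begin{proof}
From any initial condition, $u_1$ vanishes or has a seed with probability at least $c$. This follows from \eqref{feller} if the mass is at most $1$, and from Corollary \ref{seeds}(a) otherwise. By Lemma \ref{pos}, $u_S$ then vanishes or occupies a site with probability at least $c'$.

Construct $u$ in rounds. The first stage of a round runs the solution for time $S$. If the result is zero, the round is the last. If it is non-zero but occupies no site, a new round begins. Otherwise apply Lemma \ref{perc} at an occupied site. A new round begins after time $\zeta S$ if $\zeta<\infty$, and the round is the last if $\zeta=\infty$.

Let $\kappa S$ be the end of the first stage of the last round. Lemma \ref{restart} gives $\PP(\kappa>n)\le Ce^{-cn}$. Since $\tau<\infty$ implies $\tau\le\kappa S$, we obtain \eqref{e1}.

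Now let $f$ be supported in $[-Mn/100,Mn/100]$, and fix a sufficiently small $\delta\le1/50$. By Lemma \ref{speed}, outside an event of probability $Ce^{-cn}$ we have $\kappa\le\delta n$, and $u_{\kappa S}$ is supported in $[-Mn/50,Mn/50]$. A last round with $\zeta=\infty$ then starts at a site $j$ with $|j|\le n/50+1$. Since $1.8(n-\kappa)-|j|\ge1.7n$ for large $n$,
\begin{equation}\label{dense}
\PP_f\big(u_{nS}\not\equiv0,\ u_{nS}\text{ occupies fewer than $1.7n$ sites in }[-n,n]\big)\le Ce^{-cn}.
\end{equation}
Take $b=M/(300S)$. For $f$ supported in $[-bt,bt]$, the bound \eqref{dense} holds for all $n\ge t/(3S)$. We may assume that $t$ is large.

A function occupying $1.7n$ sites in $[-n,n]$ has right marker greater than $Mn/2$. By the strong Markov property and Lemma \ref{speed}, the probability that $R_s\le1$ for some $s\in[(n-1)S,nS]$ and $R_{nS}>Mn/2$ is at most $Ce^{-cn}$. Sum this bound and \eqref{dense} over $n\ge t/S$, and add \eqref{e1}. This proves \eqref{e2}.

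For \eqref{e3}, write $t=2nS+s$ with $s\in[1,2S+1)$. Let $u,\tilde u$ be independent solutions from $f,g$. By duality,
\[
\EE_fe^{-2\ip{u_t}g}=\EE\,\Psi(u_{nS},\tilde u_{nS}),\qquad\text{where }\ \Psi(f',g')=\EE_{f'}e^{-2\ip{u_s}{g'}}.
\]
One of the two solutions is extinct at time $nS$ with probability at most $q(f)+(1-q(f))q(g)$. By \eqref{dense}, the probability that both are alive but occupy fewer than $n$ common sites is at most $Ce^{-cn}$.

It remains to bound $\Psi(f',g')$ when $f',g'$ occupy $n$ common sites. By Lemma \ref{pos} and continuity in $s$, there is $c_1>0$ such that
\[
\EE_\phi\big[1-e^{-2\ip{u_s}{\phi_y}}\big]\ge2c_1\qquad(y\in\ZZ,\ |y|\le4L,\ 1\le s\le2S+1).
\]
For $D$ large, this expectation is still at least $c_1$ when restricted to paths that stay in $[-D,D]$ up to time $s$. Among the seeds of $f'$ at common sites, select at least $cn$ whose mutual distances exceed $2D$. Lemma \ref{disjoint} gives $\Psi(f',g')\le(1-c_1)^{cn}$.
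\end{proof}

\section{The speed and shape of the front}\label{S4}

Let $\theta>\theta_c$. We first show that a surviving solution eliminates all second-class mass in a linearly growing interval. Second-class mass that starts far to the left cannot cross this interval, so it never affects the front.

\subsection{Coupling two fronts}

\begin{lemma}\label{barrier}
In the two-class coupling, let $v_0$ be supported in $[-bt,bt]$ and let $w_0\in\Ct$ be arbitrary. Then
\[
\PP\big(v_{t+1}\not\equiv0,\ w_{t+1}\not\equiv0\text{ on }[-bt/2,bt/2]\big)\le Ce^{-ct}.
\]
\end{lemma}

\begin{proof}
Let $t$ be large. Put $u=v+w$, $A=\{v_{t/2}\not\equiv0\}$ and $p=1-q(v_0)$. Let $\chi=\chi_{[-bt+1,bt-1]}$ and $g=\lambda\chi$, where $\lambda>0$. By \eqref{e1} and \eqref{e3},
\[
\EE\big[e^{-2\ip{v_t}g};A\big]=\EE e^{-2\ip{v_t}g}-\PP(A^c)\le p\,q(g)+Ce^{-ct}.
\]
By the Markov property, duality and \eqref{e1},
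\[
\EE\big[e^{-2\ip{u_t}g};A\big]\ge\PP(A)\,\PP_g(\tau\le t/2)\ge p\,q(g)-Ce^{-ct}.
\]
The constants do not depend on $\lambda$. The difference $e^{-2\ip{v_t}g}-e^{-2\ip{u_t}g}$ is non-negative, and it is at least $2e^{-2}\lambda\ip{w_t}\chi$ when $\ip{u_t}g\le1$. By Lemma \ref{local}(a), $\PP(\ip{u_t}g>1)\le C\lambda t$. Hence
\[
\EE\big[1\wedge\ip{w_t}\chi;A\big]\le C\lambda^{-1}e^{-ct}+C\lambda t,
\]
which is exponentially small for $\lambda=e^{-ct/2}$.

Split $w_t$ into $\chi w_t$ and the two parts of $(1-\chi)w_t$. Given $\SF_t$, $w_{t+1}$ is dominated by the sum of three solutions started from these pieces. The first survives one unit of time with probability at most $C(1\wedge\ip{w_t}\chi)$, by \eqref{feller}. The other two reach $[-bt/2,bt/2]$ with probability at most $Ce^{-ct}$, by Lemma \ref{speed}.
\end{proof}

\begin{proposition}\label{couple}
Let $b'=b/5$. If $R(f),R(f')<\infty$, there are solutions $u,u'$ from $f,f'$ and a random time $\kappa$ with $\PP(\kappa>t)\le Ce^{-ct}$ such that the following holds when both solutions survive. For $t\ge\kappa$, the difference $R(u_t)-R(u'_t)$ is constant, and
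\[
\hat u_t=\hat u_t'\quad\text{on }[-b'(t-\kappa),0].
\]
\end{proposition}

\begin{proof}
By Lemma \ref{pos}, fix $r$ such that $\PP_\phi(u_1\ge\phi,\ \mathrm{supp}\,u_1\subset[-r,r])>0$. We use rounds with three stages, involving constants $n_1,D$ chosen below. When a stage fails, a new round starts from the current states.

\emph{Stage 1.} Run $u,u'$ independently for one unit of time. If one of them is extinct, the round is the last. If both have leading seeds, go on. Otherwise the stage fails. By Corollary \ref{seeds}(b), it does not fail with probability at least $c$.

\emph{Stage 2.} Use separate spatial coordinates for the two solutions, so that both leading seeds are at $0$. Let $v$ be a solution from $\phi$. Given $v$, let $w,w'$ be independent second-class processes started from the two remainders. Continue the solutions as
\[
u=v+w,\qquad u'=v+w'.
\]
The stage succeeds if, after one unit of time,
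\[
v\ge\phi,\qquad\mathrm{supp}\,v\subset[-r,r],\qquad R(w+w')\le-D.
\]
Both remainders have right marker at most $a$. By Lemma \ref{local}(b), the stage succeeds with probability at least $c(D)>0$.

\emph{Stage 3.} Reset the clock to $0$ and keep running $(v,w,w')$. For $n\ge n_1$ let
\[
G_n=\big\{R(v_t)>0\text{ and }R(w_t+w_t')\le-b't\text{ for all }t\in[n,n+1]\big\}.
\]
The stage fails at time $n+1$ for the first $n\ge n_1$ such that $G_n$ does not occur. If there is no such $n$, the round is the last.

Let $E_n=\{v_n\not\equiv0,\ R(w_n+w_n')\le0\}$. For large $n$, Lemma \ref{barrier} shows that $R(w_n+w'_n)\le-2b'n$ on $E_n$, outside an event of probability $Ce^{-cn}$. With Lemma \ref{speed} and \eqref{e2}, this gives
\[
\PP(E_n\setminus G_n)\le Ce^{-cn},
\]
where the constants do not depend on $n_1$ or $D$. Moreover $G_{n-1}\subset E_n$, and Lemma \ref{speed} gives $\PP(E_{n_1}^c)\le q(\phi)+Ce^{(\theta+1)n_1-D}$. So the stage fails at time $n+1>n_1+1$ with probability at most $Ce^{-cn}$. Its total probability of failure is at most
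\[
q(\phi)+Ce^{(\theta+1)n_1-D}+Ce^{-cn_1}.
\]
Choose first $n_1$ and then $D$ so that this is less than $1$.

Lemma \ref{restart} now applies. Let $\kappa$ be the starting time of the last round plus $n_1+2$. If both solutions survive, all the events $G_n$ occur in that round. From time $\kappa$ on, both fronts are then the front of $v$, to the depth claimed.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

\emph{Part (a) and uniqueness.} Let $\nu$ be any travelling wave, and let $A$ be a front event of depth $b't/2$. Proposition \ref{couple}, used on $\{\kappa\le t/2\}$, gives
\[
|\PP_f(u_{t+\cdot}\in A)-\PP_{f'}(u_{t+\cdot}\in A)|\le Ce^{-ct}+q(f)+q(f').
\]
Integrating over $f'$ with respect to $\nu$ yields
\[
|\PP_f(u_{t+\cdot}\in A)-\PP_\nu(A)|\le Ce^{-ct}+q(f).
\]
Apply this with initial condition $u_t$, on the event $\{\tau>t\}$. Since $\EE_f[q(u_t);\tau>t]=\PP_f(t<\tau<\infty)$,
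\[
|\PP_f(u_{2t+\cdot}\in A)-\PP_f(\tau>t)\PP_\nu(A)|\le Ce^{-ct}+\PP_f(t<\tau<\infty).
\]
Now \eqref{e1} proves (a). Taking $f=\phi$ in (a) determines the law of $\nu$ on every interval $[-\ell,0]$. Hence $\nu$ is unique.

\emph{Integrability.} By (a) with $f=\phi$,
\[
(1-q(\phi))\,\PP_\nu\Big(\inf_{s\ge0}R_s<-y\Big)\le\PP_\phi(R_t>y)+\PP_\phi\Big(\tau>t,\ \inf_{s\ge t}R_s\le0\Big)+Ce^{-ct}.
\]
Take $t=y/(2\theta+2)$. Lemma \ref{speed} and \eqref{e2} give
\begin{equation}\label{back}
\PP_\nu\Big(\inf_{s\ge0}R_s<-y\Big)\le Ce^{-cy}.
\end{equation}
Together with Lemma \ref{speed}, this shows that $\sup_{s\le1}|R_s|$ has an exponential tail under $\PP_\nu$. Define $B=\EE_\nu R_1$. The function $t\mapsto\EE_\nu R_t$ is additive and locally bounded, so it equals $Bt$.

\emph{Part (b).} Let $Y_n=R_n-R_{n-1}$. Under $\PP_\nu$ the sequence $(Y_n,\hat u_n)_{n\ge1}$ is stationary. It is mixing by (a) and the Markov property, because $q(u_k)=0$ almost surely and its $\sigma$-field is generated by an algebra of front events. The ergodic theorem gives $R_n/n\to B$. The Borel--Cantelli lemma extends this to real times.

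The set $A$ of surviving paths with $R_s/s\to B$ is a front event of depth $0$, and it is invariant under time shifts. Letting $t\to\infty$ in (a) gives $\PP_f(A)=1-q(f)$, as required.

For $q(f)=0$ put $h_n(f)=\EE_fY_n-B$, and let $\bar Y_n=(-n)\vee(Y_n\wedge n)$. Part (a) and the exponential tail under $\PP_\nu$ give $|\EE_f\bar Y_n-B|\le Ce^{-cn}$. Lemma \ref{speed} gives $\EE_f(Y_n-n)_+\le Ce^{-n}$. Also $\EE_\nu(Y_n-\bar Y_n)^2\le Ce^{-cn}$. Consequently
\begin{equation}\label{hn}
h_n(f)\le Ce^{-cn}\quad\text{for all such }f,\qquad\|h_n\|_{L^2(\nu)}\le Ce^{-cn}.
\end{equation}
Sum the first bound, and use Lemma \ref{speed} on $[\lfloor t\rfloor,t]$. This gives $\EE_fR_t\le R(f)+Bt+C$.

\emph{Part (c).} We use Gordin's martingale approximation \cite{G69}. By \eqref{hn}, $h=\sum_nh_n$ converges in $L^2(\nu)$, and $h\le C$. The Markov property gives $\EE_fh(\hat u_1)=h(f)-h_1(f)$ for $\nu$-almost every $f$. So, under $\PP_\nu$,
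\[
M_n=R_n-Bn+h(\hat u_n)-h(u_0)
\]
is a square-integrable martingale with stationary ergodic increments. Let $\sigma^2=\EE_\nu M_1^2$.

If $\sigma=0$, then for $\nu$-almost every $f$ we would have $R_1\ge B+h(f)-C$, $\PP_f$-almost surely. This contradicts Lemma \ref{local}(b), so $\sigma>0$.

The invariance principle for such martingales \cite[Theorem 18.3]{B99} shows that $M_{\lfloor n\cdot\rfloor}/(\sigma\sqrt n)$ converges to Brownian motion. Since $h\in L^2(\nu)$, we have $n^{-1/2}\max_{k\le n}|h(\hat u_k)|\to0$ in probability. The increments $R_t-R_{\lfloor t\rfloor}$ are tight. This proves both claims of (c) under $\PP_\nu$.

Under $\PP_f(\,\cdot\mid\tau=\infty)$, the law of $(R_{k+s}-R_k)_{s\ge0}$ is within $Ce^{-ck}/(1-q(f))$ of its law under $\PP_\nu$, in total variation. A fixed time shift $k$ and the offset $R_k$ disappear in the scaling limit. Letting $k\to\infty$ after that limit proves (c).

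Finally, if $B\le0$, the central limit theorem would give $\liminf_t\PP_\nu(R_t<-y)\ge1/2$ for every $y$. This contradicts \eqref{back}, so $B>0$.\qed

\subsection{Proof of Theorem \ref{T2}}

Let $f_k=f\chi_{[-k,k]}$. We first check that
\begin{equation}\label{qk}
q(f_k)\downarrow q(f)\qquad\text{for every }f\in\Ct.
\end{equation}
If $\ip f1<\infty$, subadditivity and \eqref{feller} give $q(f)\ge q(f_k)e^{-2\theta\ip{f-f_k}1}$. Otherwise $N(f_k)\to\infty$. Corollary \ref{seeds}(a), which holds for every choice of seed function, and \eqref{small} then give $q(f_k)\to0$.

The laws of $u_1$ under $\PP_f$, $f\in\Ct$, form a tight family. This follows from the uniform moment bounds in \cite[Lemmas 3.3--3.4]{T96}, as in the proof of \cite[Proposition 2.2]{K17}. By \eqref{mu}, it therefore suffices to prove for $g\in\Cc$ that
\begin{equation}\label{lap}
\EE_fe^{-2\ip{u_t(\gamma t+\cdot)}g}\longrightarrow q(f)+(1-q(f))q(g).
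\end{equation}
By duality the left side is at least $1-\PP_f(\tau>t/2)\PP_g(\tau>t/2)$, which has this limit.

For the upper bound, monotonicity and \eqref{qk} allow us to assume $f\in\Cc\setminus\{0\}$. The case $\gamma=0$ is \eqref{e3}. By symmetry it remains to treat $0<\gamma<B$. Put $s=\gamma t/B$, so that $R_s-\gamma t=o(t)$ on survival. At time $s$, multiply the solution by $\chi_{[R_s-k,R_s+k]}$. This only increases the left side of \eqref{lap}. Then apply \eqref{e3}, centred at $\gamma t$, for the remaining time $t-s$. By Theorem \ref{T1}(a), the upper limit in \eqref{lap} is at most
\[
q(f)+(1-q(f))\Big(q(g)+\int q(h\chi_{[-k,k]})\,\nu(dh)\Big).
\]
The integral tends to $0$ as $k\to\infty$, by \eqref{qk}.\qed

\section{Proof of Theorem \ref{T3}}\label{S5}

\subsection{The critical value}

Suppose that survival is possible at $\theta$, and take $\phi,L,S$ from Proposition \ref{brick}. By \eqref{gir}, the law of $u^J$ on $[0,S]$ with parameter $\theta'$ has a density with respect to its law with parameter $\theta$. This density tends to $1$ almost surely as $\theta'\to\theta$. By Fatou's lemma, the finitely many strict inequalities in Proposition \ref{brick} persist for some $\theta'<\theta$. Lemma \ref{perc} then gives survival from $\phi$ at $\theta'$, with probability at least $2/3$. Hence $\theta>\theta'\ge\theta_c$, which proves (a).

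\subsection{Below the critical value}

For $t>0$ let $\rho_\theta(t)$ be the least constant such that
\[
\PP^\theta_f(\tau>t)\le2\rho_\theta(t)\ip f1\qquad\text{for all }f\in\Cc.
\]
It is finite by \eqref{feller}, and positive and non-increasing in $t$. The proof of Lemma \ref{local}(a) shows that
\begin{equation}\label{rho}
\EE_f^\theta\ip{u_t}g\le\rho_\theta(t)\ip g1\qquad(f,g\in\Ct).
\end{equation}

\begin{lemma}\label{ineq}
For all $\theta,\delta,s,t>0$, we have $\ \delta\,\rho_\theta(t+s)\le\rho_\theta(t)\,\rho_{\theta+\delta}(s)$.
\end{lemma}

\begin{proof}
Fix $f\in\Cc$ and $\lambda>0$. In this proof $C$ may depend on $f,\lambda,s,t$. Under $\PP_f^\theta$ consider the martingale
\[
M_r=\EE^\theta_f\big[1-e^{-2\lambda\ip{u_{t+s}}1}\mid\SF_r\big],\qquad0\le r\le s.
\]
We claim that there is a predictable $H$ with $0\le H\le2\rho_\theta(t)$ such that
\begin{equation}\label{rep}
M_s=M_0+\int_0^s\!\!\int H\sqrt u\,dW.
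\end{equation}

Let $r_k=ks/n$. Let $\tilde u$ be an independent solution started from the constant $\lambda$, and write $\tilde\EE$ for the expectation over $\tilde u$. For $r\in[r_k,r_{k+1}]$ put $\psi_r=P_{r_{k+1}-r}\,\tilde u_{t+s-r_{k+1}}$. By duality, $M_{r_{k+1}}$ is the value of $\tilde\EE[1-e^{-2\ip{u_r}{\psi_r}}]$ at $r=r_{k+1}$. Apply It\^o's formula on $[r_k,r_{k+1}]$, average over $\tilde u$, and subtract the conditional expectation given $\SF_{r_k}$. We obtain
\[
M_{r_{k+1}}-M_{r_k}=\int_{r_k}^{r_{k+1}}\!\!\int H^n\sqrt u\,dW+D_k-\EE[D_k\mid\SF_{r_k}],
\]
where
\[
H_r^n=2\tilde\EE\big[\psi_re^{-2\ip{u_r}{\psi_r}}\big],\qquad
D_k=2\int_{r_k}^{r_{k+1}}\tilde\EE\Big[e^{-2\ip{u_r}{\psi_r}}\big(\ip{\theta u_r-u_r^2}{\psi_r}-\ip{u_r}{\psi_r^2}\big)\Big]dr.
\]
By \eqref{rho}, $0\le H^n\le2\rho_\theta(t)$. By \eqref{mom}, $\tilde\EE\psi_r(x)^2\le C$ and $\EE\ip{u_r+u_r^2}1^2\le C$. Hence $\EE D_k^2\le Cn^{-2}$. The centred errors are orthogonal, so their sum tends to $0$ in $L^2$. Thus $H^n$ is Cauchy in $L^2(u_r(x)\,dx\,dr\,d\PP)$, and its limit satisfies \eqref{rep}.

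Now pass to the equivalent law $\PP_f^{\theta+\delta}$. By Girsanov's theorem, $M_s=M_0+M'_s+\delta I$, where $I=\int_0^s\ip{H_r}{u_r}\,dr$ and $M'$ is a continuous local martingale with $\langle M'\rangle_s\le2\rho_\theta(t)I$. Let $\alpha=\delta/\rho_\theta(t)$. Then $\alpha\delta I\ge\frac12\alpha^2\langle M'\rangle_s$. Since $M_s=0$ on $\{\tau\le s\}$,
\[
\PP_f^{\theta+\delta}(\tau\le s)\le\EE_f^{\theta+\delta}e^{-\alpha M_s}\le e^{-\alpha M_0}.
\]
As $\lambda\to\infty$, $M_0$ tends to $\PP_f^\theta(\tau>t+s)$. Apply the resulting bound to $f/k$. Subadditivity gives $\PP^\theta_{f/k}(\tau>t+s)\ge\PP_f^\theta(\tau>t+s)/k$, so
\[
2\rho_{\theta+\delta}(s)\ip f1/k\ge1-\exp\big(-\alpha\PP_f^\theta(\tau>t+s)/k\big).
\]
Multiply by $k$ and let $k\to\infty$. As $f$ was arbitrary, $\alpha\rho_\theta(t+s)\le\rho_{\theta+\delta}(s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(b)]
We first show that $\rho=\rho_{\theta_c}$ tends to $0$. Start the critical equation from the constant $\lambda$, and let $m_\lambda(r)=\EE u_r(0)$. By \eqref{rho}, $m_\lambda\le\rho$. By duality, $\PP_f(\tau>r)\le2\ip f1\lim_{\lambda\to\infty}m_\lambda(r)$. Hence $m_\lambda\uparrow\rho$.

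The equation gives $m_\lambda'(r)=\theta_cm_\lambda(r)-\EE u_r(0)^2$. So $\int_s^{s+1}\EE u_r(0)^2dr\le(1+\theta_c)\rho(1)$ for $s\ge1$. Take $g\in\Cc$ of mass $1$. Duality and the inequality $x\le1-e^{-x}+x^2/2$ give
\[
2\epsilon\,m_\lambda(r)\le\PP_{\epsilon g}(\tau>r)+2\epsilon^2\,\EE u_r(0)^2.
\]
Integrate over $[s,s+1]$ and let $\lambda\to\infty$. This yields $\rho(s+1)\le\PP_{\epsilon g}(\tau>s)/(2\epsilon)+C\epsilon$. By part (a), $\rho(s)\to0$.

Let $\theta<\theta_c$ and $\delta=\theta_c-\theta$. Choose $s$ with $\rho(s)\le\delta/2$. Lemma \ref{ineq} gives $\rho_\theta(t+s)\le\rho_\theta(t)/2$. Hence $\rho_\theta(t)\le Ce^{-2c_1t}$ for $t\ge1$ and some $c_1>0$. This is the first claim.

For the second, assume $R(f)\le0$ and put $y_n=e^{c_1n}$. By \eqref{rho}, the expected mass of $u_n$ in $[-3y_n-1,y_n]$ is at most $Ce^{-c_1n}$. By Lemma \ref{speed}, $R_n\le y_n$ outside an event of summable probability. Split $u_n$ into a part with right marker at most $-3y_n$ and a part supported in $[-3y_n-1,\infty)$. By \eqref{feller}, the solution from the second part dies within one unit of time, again outside an event of summable probability. Subadditivity and Lemma \ref{speed} now give
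\[
\sum_n\PP_f\Big(\sup_{n+1\le t\le n+2}R_t>-2y_n\Big)<\infty.
\]
The Borel--Cantelli lemma proves the claim for any $c<c_1$.
\end{proof}

\section{Appendix}

\subsection{Superprocess estimates}

Let $P_t$ be the semigroup generated by $\partial_{xx}$. A solution of \eqref{spde} is dominated by the superprocess $\bar X$ obtained by deleting the term $-u^2$. In particular, compact supports stay bounded on bounded time intervals, and
\begin{equation}\label{feller}
\PP_f(\tau\le t)\ge\exp\Big(-\frac{2\theta\ip f1}{1-e^{-\theta t}}\Big);
\end{equation}
see \cite[Remark 2.1(ii)]{K17}. The moment formulas for superprocesses \cite{KS88,P02} show that each cumulant of $\bar X_s(x)$ is at most a constant times $P_sf(x)$ on bounded time intervals. For $s\le t$ they give
\begin{equation}\label{mom}
\EE\bar X_s(x)^k\le C_{k,t}\big(P_sf(x)+(P_sf(x))^k\big),\qquad\EE\ip{\bar X_s}1^2\le C_t\big(\ip f1+\ip f1^2\big).
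\end{equation}

\emph{Super-Brownian motion} is the solution $X$ of $\partial_tX=\partial_{xx}X+\sqrt X\dot W$. It is also dominated by $\bar X$. We use three known facts about it, for initial conditions $f\in\Cc$.

First, by Dawson's Girsanov theorem (see \cite[Section IV.1]{P02} and \cite[Section 2]{T96}), $\PP_f$ is equivalent on $\SF_t$ to the law of $X$, with density
\begin{equation}\label{gir}
\exp\Big(\int_0^t\!\!\int(\theta-X)\sqrt X\,dW-\frac12\int_0^t\ip{(\theta-X_s)^2}{X_s}\,ds\Big).
\end{equation}
The last integral is finite under both laws, because paths are continuous with bounded support.

Second, $X$ has the cluster representation \cite[Section II.7]{P02}
\begin{equation}\label{cluster}
X_{1/2}\overset{d}{=}\sum_iZ_i(\cdot-y_i).
\end{equation}
The roots $y_i$ form a Poisson process of intensity $4f(y)\,dy$, and the clusters $Z_i\in\Cc$ are i.i.d.\ and independent of the roots. By the Markov property of the canonical measure, the law of $Z_i$ is a mixture of laws of $X_{1/4}$, started from non-zero states and conditioned on non-extinction.

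Third, the laws of $X_s$ and $X_t$ are equivalent for all $s,t>0$ and any two non-zero finite initial measures (Evans and Perkins \cite{EP91}).

\begin{lemma}\label{pos}
If $f\in\Cc\setminus\{0\}$, $\psi\in\Cc$ and $t>0$, then $\PP_f(u_t\ge\psi)>0$ and $\PP(Z_1\ge\psi)>0$.
\end{lemma}

\begin{proof}
Start $X$ from a function that exceeds $\psi+1$ on the support of $\psi$. By continuity, $X_s\ge\psi$ with positive probability for small $s$. The third fact extends this to all positive times and non-zero initial states. The first two facts then give the claims.
\end{proof}

\subsection{Coupling techniques}\label{A2}

The \emph{two-class coupling} is the following construction; see \cite[Lemma 2.1.7]{MT94} and \cite[Section 2, Remark 2.1(i)]{K17}. Let $v$ solve \eqref{spde}. Given $v$, let the \emph{second-class process} $w$ solve
\[
\partial_tw=\partial_{xx}w+(\theta-2v)w-w^2+\sqrt w\,\dot W',
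\]
with an independent noise and $w_0\in\Ct$. This equation is well posed in law by \cite[Theorem 2.2]{T96}. The pair $(v,w)$ is Markov, and $v+w$ solves \eqref{spde} in the joint filtration. Conditionally on $v$, the process $w$ is stochastically dominated by a solution of \eqref{spde} from $w_0$.

Two consequences are \emph{monotonicity}, meaning that $\PP_f$ is stochastically increasing in $f$, and \emph{subadditivity}, meaning that a solution from $f+g$ is dominated by the sum of independent solutions from $f$ and $g$. For solutions that stay apart there is a reverse inequality.

\begin{lemma}\label{disjoint}
Let $K_1,\dots,K_k$ be disjoint closed intervals. Let $v^1,\dots,v^k$ be independent solutions or pruned processes, with $v_0^i$ supported in $K_i$ and $\sum_iv_0^i\le f$. On an extension of the probability space there is a solution $u$ from $f$ such that
\[
u_t\ge\sum_iv_t^i\,\1\{\mathrm{supp}\,v_s^i\subset K_i\text{ for all }s\le t\}\qquad\text{for all }t.
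\]
\end{lemma}

\begin{proof}
Let $\sigma_i=\inf\{t:\mathrm{supp}\,v_t^i\not\subset K_i\}$ and $V_t=\sum_iv^i_t\1_{\{t\le\sigma_i\}}$. The integers and the stopping times $\sigma_i$ divide time into a locally finite family of stretches. On each stretch $V$ solves \eqref{spde}, because its summands have disjoint supports. Run a second-class process $w$ against $V$ on each stretch, starting with $w_0=f-V_0$. At each dividing time, add to $w$ whatever $V$ loses. Then $u=V+w$ is continuous and solves \eqref{spde}.
\end{proof}

\subsection{Positive correlations}

\begin{lemma}\label{fkg}
Let $\xi_k=u^J_k$ with $\xi_0\in\Cc$ deterministic. Let $\Sigma_1,\dots,\Sigma_r$ be finite sums of variables of the form $N_I(\xi_k)$. Then
\[
\PP(\Sigma_1\le K,\dots,\Sigma_r\le K)\ge\prod_i\PP(\Sigma_i\le K).
\]
\end{lemma}

\begin{proof}
Call a random element \emph{associated} if any two bounded continuous increasing functions of it are non-negatively correlated. A contact process started from a deterministic configuration is associated at each time, by Harris' theorem \cite{H77}. By \cite[Theorem 1]{MT95}, after a rescaling of constants, $u_1$ under $\PP_f$ is the limit in law of the local densities of such processes. These densities are increasing functions of the configuration. Hence $u_1$ is associated.

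The transition kernel of $(\xi_k)$ is therefore associated, and it is monotone and Feller. Let $F,G$ be bounded continuous increasing functions of $(\xi_1,\dots,\xi_n)$. Then
\[
\EE[FG\mid\SF_{n-1}]\ge\EE[F\mid\SF_{n-1}]\ \EE[G\mid\SF_{n-1}],
\]
and both factors on the right are functions of the same kind of $(\xi_1,\dots,\xi_{n-1})$. By induction, $(\xi_1,\dots,\xi_n)$ is associated.

It follows that $\EE\prod_i\varphi(\Sigma_i)\ge\prod_i\EE\varphi(\Sigma_i)$ for continuous decreasing $\varphi:\RR\to[0,1]$. This holds first for bounded intervals $I$, and then for all $I$ by monotone approximation. Let $\varphi\downarrow\1_{(-\infty,K]}$.
\end{proof}

\end{document}
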